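\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\Div}{div}

\title[Convexity of crystals in convex potentials]{Convexity of cubic crystals and of small crystals in convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q10, 53A10}
\keywords{Almgren's question, anisotropic perimeter, two-point function, Gauss map}

\begin{document}

\begin{abstract}
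Almgren asked whether a crystal of prescribed volume, at equilibrium in a convex potential, must be convex. We prove that this is true in $\R^3$, for every volume, when the surface tension and the strictly convex potential have the symmetries of the cube. Without any symmetry, we prove it for small volumes in every dimension. In both results the surface tension may be any convex one-homogeneous positive function: it need not be smooth, elliptic or crystalline. The proofs combine the two-point function of De Philippis and Goldman with estimates on the multiplicity of the Gauss map.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
By a \emph{surface tension} we mean a convex, positively one-homogeneous function $\Phi:\R^d\to\R$ which is positive away from the origin. It is the support function of a convex body $W$, the \emph{Wulff shape}. We call $\Phi$ \emph{regular} if it is smooth away from the origin and $D^2\Phi(v)$ is positive definite on $v^\perp$ for all $v\neq0$. Given a coercive potential $g:\R^d\to\R$, the equilibrium shapes of a crystal of volume $V$ are the solutions of
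\begin{equation}\label{PV}\tag{$P_V$}
\min_{|E|=V}\mathcal F(E),\qquad
\mathcal F(E)=P_\Phi(E)+\int_E g,\qquad
P_\Phi(E)=\int_{\partial^*E}\Phi(\nu).
\end{equation}
Here $E$ ranges over sets of finite perimeter, identified up to null sets, and $\nu$ is the outer normal. The following problem goes back to Almgren, see \cite{McC,FM}.

\medskip
\noindent{\bf Question:} \emph{Does convexity of $g$ force the solutions of \eqref{PV} to be convex?}
\medskip

In the plane the answer is positive, by work of McCann \cite{McC} and of De Philippis and Goldman \cite{DG}; see Indrei \cite{I} for non-smooth data. For $d\ge3$, minimisers are connected if the data are regular and $g$ is strictly convex \cite{DG}. They are convex for large volumes, where the constraint can be replaced by a Lagrange multiplier \cite{CC,BDG}. For small volumes, convexity is known for two special classes of surface tensions. Figalli and Maggi \cite{FM} treat smooth elliptic $\Phi$ by regularity theory, and Figalli and Zhang \cite{FZ} treat the case where $W$ is a polytope. These results do not need $g$ to be convex, but neither applies to a Wulff shape having both facets and curved parts.

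Much less is known at intermediate volumes. Baer \cite{Baer} proved convexity for a class of crystals under gravity which symmetrisation reduces to a one-dimensional problem. For regular data in $\R^3$, Indrei and Karakhanyan \cite{IK} give an alternative between convexity for all volumes and the degeneration of a stability modulus at a critical volume. The general question is stated as open in \cite{BDG}.

\subsection{Main results}
Let $\G$ be the symmetry group of the cube $[-1,1]^3$, which consists of the $48$ signed permutations of the coordinates. It is the point group of rock salt, of diamond and of the cubic metals. Our main result answers Almgren's question for such crystals in the whole range of volumes.

\begin{theorem}\label{thm:cubic}
Let $d=3$. Let $\Phi$ be a surface tension and let $g$ be strictly convex and coercive. Assume that $\Phi$ and $g$ are invariant under $\G$. Then, for every $V>0$, every minimiser of \eqref{PV} is convex.
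\end{theorem}

\begin{remark}
Every radial potential is $\G$-invariant. If $g$ is convex but not strictly convex, we can apply the theorem to $g+\eps|x|^2$ and let $\eps\to0$. This gives a convex minimiser for every $V$.
\end{remark}

For regular data the proof does not use minimality, or even stability.

\begin{theorem}\label{thm:crit}
In the setting of Theorem \ref{thm:cubic}, let $\Phi$ be regular and $g$ smooth. Let $E\subset\R^3$ be a bounded open set with smooth boundary, whose anisotropic mean curvature $H$ is such that $H+g$ is constant on $\partial E$. Then $E$ is convex.
\end{theorem}

Our last result settles the small volume case of the question, with no assumption of symmetry or regularity.

\begin{theorem}\label{thm:small}
Let $d\ge2$, let $\Phi$ be any surface tension and let $g:\R^d\to\R$ be convex and coercive. There is $V_0>0$ such that, for $V\le V_0$, every minimiser of \eqref{PV} is convex.
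\end{theorem}

\begin{remark}
We do not answer Almgren's question in full: intermediate volumes without symmetry are not covered. We also make no claim about uniqueness.
\end{remark}

\subsection{Idea of proof and structure of the paper}
We start from the two-point function of \cite{DG},
\begin{equation}\label{e:S}
S(x)=\max_{y\in\overline E}\la\nu(x),y-x\ra\ge0.
\end{equation}
It vanishes identically only if $E$ is convex, and it is a subsolution of the Jacobi operator $L$. A positive strict supersolution of $L$ would therefore force $S\equiv0$. In general there is none, because a minimiser is stable only under variations that preserve the volume. We look instead for a function $\psi$ which is a supersolution \emph{when tested against $S$}:
\begin{equation}\label{e:goal}
\int_{\partial E}S\,L\psi\le-c\int_{\partial E}S.
\end{equation}
Our candidate is $\psi=\la x,\nu\ra-r\Phi(\nu)$, which is the test function of Barbosa and do Carmo \cite{BdC} in the anisotropic form of Palmer \cite{Pal}.

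In $\R^3$ we take for $rW$ about \emph{half} of the Wulff shape of volume $V$. For constant mean curvature this choice corresponds to Bonnet's parallel surface of constant Gauss curvature. The only unfavourable term in $L\psi$ is then a multiple of the Gauss curvature. This term has the right sign after integration against $S$, because each secondary maximum of a height function is paired with a lower saddle. (Reading curvature integrals as counts of critical points is an idea of Chern and Lashof \cite{CL}.) Cubic symmetry is used to find a radius $r$ for which \eqref{e:goal} and $\psi\ge0$ hold together.

For Theorem \ref{thm:small} we take $r$ close to the full radius. Almgren's convex hull argument \cite{Alm} shows that $\{S>0\}$ has small area. On the part of this set where $L\psi$ has the wrong sign, we correct $\psi$ by the solution of a Minkowski problem. Stability then replaces the positivity of $\psi$.

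None of the constants depends on derivatives of $\Phi$, and the estimates tolerate small non-convex perturbations of $g$. This is what allows us to reach every minimiser for every surface tension.

Section \ref{s:pre} collects preliminary material. Theorems \ref{thm:cubic} and \ref{thm:crit} are proved in Section \ref{s:cubic}, and Theorem \ref{thm:small} in Section \ref{s:small}. Appendix \ref{s:app} contains the approximation argument.

\section{Notation and preliminaries}\label{s:pre}

We set $n=d-1$, and write $\co(X)$ for the closed convex hull of a bounded set $X$ and $h_X(v)=\sup_{y\in X}\la v,y\ra$ for its support function. Wulff's inequality \cite[Chapter 20]{Mag} states that
\begin{equation}\label{e:wulff}
\int_{\partial^*E}h_Z(\nu)\ge d\,|Z|^{1/d}|E|^{n/d}\qquad\text{for every convex body }Z,
\end{equation}
with equality for $E=Z$.

\subsection{Differential geometry}
Let $\Phi$ be regular and let $M$ be a smooth hypersurface with normal $\nu$. We denote by $A=d\nu$ its second fundamental form, so that $A\ge0$ on boundaries of convex sets. We put
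\[
N=D\Phi(\nu)\in\partial W,\qquad T=D^2\Phi(\nu)|_{\nu^\perp},\qquad H=\tr(TA),\qquad K=\det(TA).
\]
The eigenvalues $\kappa_1,\dots,\kappa_n$ of $dN=TA$ are real and have the same signs as those of $A$. Determinants of Hessians of one-homogeneous functions are always taken on the tangent space to the sphere.

Suppose that $H=f$ on $M$, where $f$ is a smooth function on $\R^d$. The Jacobi operator and its bilinear form are
\begin{align*}
L\varphi&=\Div_M(T\nabla\varphi)+\big(\tr(TA^2)+D_\nu f\big)\varphi,\\
Q(\varphi,\zeta)&=\int_M\la T\nabla\varphi,\nabla\zeta\ra-\big(\tr(TA^2)+D_\nu f\big)\varphi\zeta,
\end{align*}
and $Q(\varphi)=Q(\varphi,\varphi)$. Under a deformation with normal velocity $\varphi$, the derivative of $H-f$ is $-L\varphi$. Applying this to translations and dilations gives
\begin{equation}\label{e:jac}
L\nu_i=\partial_if,\qquad L\la x,\nu\ra=f+\la Df,x\ra .
\end{equation}
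If $k$ is one-homogeneous and smooth away from the origin, the chain rule and the identity $k(\nu)=\la Dk(\nu),\nu\ra$ then give
\begin{equation}\label{e:jack}
L\big(k(\nu)\big)=\tr\big(ATA\,D^2k(\nu)\big)+\la Df,Dk(\nu)\ra.
\end{equation}
In particular $L(\Phi(\nu))=\sum_i\kappa_i^2+\la Df,N\ra$.

\subsection{Properties of minimisers}
Our estimates are proved under the following hypotheses, where $\Lambda\ge1$ and $0\le\delta\le1$:
\begin{equation}\label{H}
\left\{
\begin{aligned}
&\Phi\text{ is regular},\quad B_{1/\Lambda}\subset W\subset B_\Lambda,\quad E\subset B_\Lambda,\quad |E|=|W|;\\
&g=\bar g+p,\text{ with $\bar g$ smooth, convex and coercive};\\
&p\text{ is smooth and }|p|,\,|Dp|,\,|D^2p|\le\delta .
\end{aligned}\right.
\end{equation}
Under \eqref{H}, the letters $c$ and $C$ denote positive constants that depend only on $d$ and $\Lambda$.

\begin{theorem}[\cite{DG}]\label{thm:DG}
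Assume \eqref{H} and let $E$ minimise \eqref{PV}.
\begin{itemize}
\item[(i)] $E$ can be taken open. Its boundary is the union of a smooth hypersurface $M$ and of a closed $\HH^{d-3}$-null set, which is empty if $d\le3$. Moreover $\partial E\cap\partial\co(E)\subset M$.
\item[(ii)] There is $\lambda\in\R$ such that $f=\lambda-g$ satisfies $H=f$ on $M$, and
\begin{equation}\label{e:mink}
nP_\Phi(E)=\int_Mf\la x,\nu\ra.
\end{equation}
\item[(iii)] $|A|\in L^2(M)$, the space $C_c^2(M)$ is dense in $W^{1,2}(M)$, and $Q(\varphi)\ge0$ for all bounded $\varphi\in W^{1,2}(M)$ with $\int_M\varphi=0$.
\item[(iv)] $S\in W^{1,2}(M)$, and $LS\ge-C\delta$ on $M$ in the sense of distributions.
\end{itemize}
Formula \eqref{e:mink} and item \textup{(iv)} also hold for every smooth set $E\subset B_\Lambda$ with $H=f$ on $\partial E$.
\end{theorem}

These facts are contained in Theorem 2.1 and Lemmas 2.2, 3.2, 3.3 and A.1 of \cite{DG}; formula \eqref{e:mink} is the first variation along dilations. Convexity of $g$ enters there only at the end of the proof of (iv). What is shown before that point is the viscosity inequality
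\[
LS(x)\ge g(y)-g(x)-\la Dg(x),y-x\ra,
\]
where $y$ attains the maximum in \eqref{e:S}. Under \eqref{H} the right-hand side is at least $-2\Lambda^2\delta$.

Let $\zeta$ be a linear combination of $\la x,\nu\ra$ and of functions $k(\nu)$ as in \eqref{e:jack}. By (iii), $\zeta\in W^{1,2}(M)$ and $L\zeta\in L^1(M)$. Density and truncation thus give
\begin{equation}\label{e:ibp}
Q(\varphi,\zeta)=-\int_M\varphi\,L\zeta\quad\text{for bounded }\varphi\in W^{1,2}(M),
\qquad Q(S)\le C\delta\int_MS.
\end{equation}
Finally, $S=h_E(\nu)-\la x,\nu\ra$. Hence \eqref{e:wulff} with $Z=\co(E)$ yields
\[
\int_MS\ge d\,|\co(E)|^{1/d}|E|^{n/d}-d\,|E|,
\]
and therefore
\begin{equation}\label{e:hull}
|\co(E)\setminus E|\le C\int_MS.
\end{equation}

\subsection{Cubic symmetry}
Let $d=3$. The group $\G$ is generated by the reflections across the planes $e^\perp$, where $e$ is one of the \emph{roots} $\pm e_i$ or $\pm e_i\pm e_j$, $i\ne j$. The cone
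\[
\mathcal C=\{x_1\ge x_2\ge x_3\ge0\}
\]
is a fundamental domain. We call a function $F$ \emph{monotone} if it is $\G$-invariant and $s\mapsto F(x+se)$ is non-decreasing on $[0,\infty)$ for every root $e$ and every $x\in e^\perp$. A set $X$ is monotone if $-1_X$ is. Invariant convex functions and sets are monotone. Convolution with a radially non-increasing kernel preserves monotonicity.

\begin{lemma}\label{l:steiner}
Let $\Phi$ be $\G$-invariant. Let $g$ be the sum of an invariant, strictly convex, coercive function and of a bounded monotone function. Then every minimiser of \eqref{PV} is equivalent to a monotone set.
\end{lemma}

\begin{proof}
Fix a root $e$ and use it as the last coordinate direction. Suppose that the sections of a polyhedron in this direction are the intervals $(t_{2i-1},t_{2i})$, $i=1,\dots,m$, of total length $\ell$. Since $\Phi$ is subadditive, and is even and convex in the last variable,
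\[
\sum_{i=1}^m\Phi(-\nabla t_{2i},1)+\Phi(\nabla t_{2i-1},-1)\ge\Phi(-\nabla\ell,2m)\ge2\Phi(-\nabla\ell/2,1).
\]
By approximation, Steiner symmetrisation about $e^\perp$ does not increase $P_\Phi$. It strictly decreases $\int_Eg$ unless it leaves $E$ unchanged. Hence a minimiser coincides with each of its nine symmetrisations, and its points of positive upper density form a monotone set.
\end{proof}

If $E$ is smooth and $\overline E$ is monotone, then for every root $e$ we have $\la\nu,e\ra\ge0$ where $\la x,e\ra>0$, and $\la\nu,e\ra=0$ where $\la x,e\ra=0$. In particular
\begin{equation}\label{e:chamber}
x\in\partial E\cap\mathcal C\quad\Longrightarrow\quad\nu(x)\in\mathcal C.
\end{equation}
The next lemma says that a monotone set cannot be thin in any direction. Equality holds for the cube and the centre of one of its faces.

\begin{lemma}\label{l:six}
Let $X\subset\R^3$ be compact and monotone. If $x$ is not an interior point of $X$, then $|X|\le6\,|\co(\G x)|$. In particular, the interior of $X$ contains every invariant convex body $Y$ with $6|Y|<|X|$.
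\end{lemma}

\begin{proof}
We may assume that $x\in\mathcal C$. A monotone set contains the segment joining any of its points to any of the nine mirror images of that point. By the Hardy--Littlewood--P\'olya theorem \cite[Chapters 2 and 5]{MOA}, it therefore contains, together with $y\in\mathcal C$, every point of $\mathcal C$ whose three partial sums do not exceed those of $y$. As $x$ is not an interior point, each $y\in X\cap\mathcal C$ satisfies at least one of
\[
y_1\le x_1,\qquad y_1+y_2\le x_1+x_2,\qquad y_1+y_2+y_3\le x_1+x_2+x_3 .
\]
The part of $X$ outside $[-x_1,x_1]^3$ consists of six congruent pieces. In the piece where $\max_i|y_i|=y_1=x_1+t$ with $t>0$, we have
\[
\max\{|y_2|,|y_3|\}\le x_2-t\qquad\text{or}\qquad|y_2|+|y_3|\le x_2+x_3-t.
\]
Integrating in $t$, we find
\[
|X|\le m(x):=8x_1^3+8x_2^3+4(x_2+x_3)^3 .
\]

The function $m^{1/3}$ is convex on $\mathcal C$. The support function of $\co(\G x)$ equals $\la x,\cdot\ra$ on $\mathcal C$, so $x\mapsto\co(\G x)$ is Minkowski additive on $\mathcal C$. By the Brunn--Minkowski inequality, $|\co(\G x)|^{1/3}$ is concave there. Both functions are one-homogeneous, so it suffices to check $m(x)\le6|\co(\G x)|$ at the generators $(1,0,0)$, $(1,1,0)$, $(1,1,1)$ of $\mathcal C$. At these points $m$ equals $8$, $20$, $48$, while $|\co(\G x)|$ equals $4/3$, $20/3$, $8$.
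\end{proof}

\section{Proof of Theorems \ref{thm:cubic} and \ref{thm:crit}}\label{s:cubic}

\subsection{The key computation}
In this subsection $d=3$ and no symmetry is assumed. We set $K^*=0$ at the points where $A$ is negative definite, and $K^*=K$ elsewhere.

\begin{lemma}\label{l:morse}
Let $\Phi$ be regular and let $E\subset\R^3$ be a bounded, connected, open set with smooth boundary. Let $a,b$ be continuous functions on $\Sp^2$ with $a\ge0$ and $b\le h_E$. Then
\begin{equation}\label{e:morse}
\int_{\partial E\cap\{\la x,\nu\ra<b(\nu)\}}a(\nu)K^*\le0,
\qquad\text{and}\qquad\int_{\partial E}S\,K^*\le0 .
\end{equation}
\end{lemma}

\begin{proof}
By Sard's theorem, for almost every $v\in\Sp^2$ both $v$ and $-v$ are regular values of $\nu$. For such a $v$, consider the finitely many $x\in\partial E$ with $\nu(x)=v$ and $\la x,v\ra<b(v)$. Let $n_i(v)$ be the number of those at which $A$ has exactly $i$ negative eigenvalues. By the area formula, the first integral in \eqref{e:morse} equals
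\[
\int_{\Sp^2}a(v)\det D^2\Phi(v)\,\big(n_0(v)-n_1(v)\big)\,dv .
\]

We claim that $n_0\le n_1$. Let $E_t=\overline E\cap\{\la x,v\ra\ge t\}$. We use Morse theory on manifolds with boundary \cite{Bra}. As $t$ decreases, the homotopy type of $E_t$ changes only when the level passes a point with $\nu=v$. At such a point a cell is attached, whose dimension is the number of negative eigenvalues of $A$. A $0$-cell creates a component, a $1$-cell lowers the number of components by at most one, and a $2$-cell does not change it.

Start from $t$ slightly smaller than $b(v)$. Since $b\le h_E$, the set $E_t$ has at least one component. The final set $\overline E$ has exactly one. Hence $1\ge1+n_0-n_1$, which proves the claim and the first inequality.

Taking $a=1$ and $b=h_E-s$ gives $\int_{\{S>s\}}K^*\le0$ for every $s>0$. The second inequality follows by integrating in $s$.
\end{proof}

\begin{lemma}\label{l:key}
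Assume \eqref{H} with $d=3$, and let $\partial E$ be smooth with $H=f=\lambda-g$. For $0<r\le1$ set $u=r\Phi(\nu)-\la x,\nu\ra$. Then
\[
Lu\ge f(rN)-\frac1r-2rK^*-C\delta .
\]
\end{lemma}

\begin{proof}
We have $\kappa_1^2+\kappa_2^2=f^2-2K$. By \eqref{e:jac}, \eqref{e:jack} and $D^2f\le\delta$,
\begin{align*}
Lu&=rf^2-f+\la Df(x),rN-x\ra-2rK\\
&\ge rf^2-2f+f(rN)-2rK-C\delta\\
&=r\Big(f-\frac1r\Big)^2+f(rN)-\frac1r-2rK-C\delta .
\end{align*}
It remains to compare $K$ with $K^*$. At the extreme points of $\co(E)$ we have $f=H\ge0$. Since $f$ is within $\delta$ of a concave function, $f\ge-2\delta$ on $\co(E)$. Where $A$ is negative definite we thus have $-2\delta\le H<0$ and $K\le H^2/4\le\delta^2$. So $K\le K^*+\delta^2$ everywhere.
\end{proof}

\subsection{Choice of the radius}
Lemma \ref{l:key} is useful when $r$ is large enough that $f>1/r$ on $rW$. We also need $r$ small enough that $u\le0$. Cubic symmetry makes the two requirements compatible.

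\begin{prop}\label{p:cubic}
Assume \eqref{H} with $d=3$. Let $\Phi$ and $\bar g$ be $\G$-invariant and let $p$ be monotone. Suppose that $E$ is open and smooth, that $\overline E$ is monotone, and that $H=f=\lambda-g$ on $\partial E$. If $\delta\le c$, then
\[
\int_{\partial E}S\le C\delta .
\]
\end{prop}

\begin{proof}
Set $V=|E|=|W|$ and
\[
\beta=\frac{11}{20},\qquad\mu=\max\Big\{2,\ \max_{\partial E}f\Big\},\qquad r=\frac12\Big(\beta+\frac1\mu\Big)<\beta .
\]
Let $u$ be as in Lemma \ref{l:key}. Since $6\beta^3<1$, Lemma \ref{l:six} gives
\begin{equation}\label{e:inner}
\beta W\subset E .
\end{equation}
In particular $0\in E$. By \eqref{e:chamber}, $\la x,\nu\ra>0$ on $\partial E$. Thus $\partial E$ is a radial graph over the sphere and $E$ is connected.

\medskip
\noindent\emph{Step 1: Two lower bounds for $f$.}
The function $F=\lambda-\bar g+\delta$ is concave and invariant, and $f\le F\le f+2\delta$. We claim that
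\begin{equation}\label{e:two}
F\ge2\ \text{ on }\beta W,\qquad F\ge\mu\ \text{ on }\beta^2W.
\end{equation}

Fix $y\in\beta W$ and put $\|x\|=\max_{R\in\G}\la-DF(y),Rx\ra$. This is an invariant norm, unless it vanishes identically. By concavity and invariance,
\begin{equation}\label{e:cone}
F(x)\le F(y)+\|y\|-\|x\|\qquad\text{for all }x.
\end{equation}
We also have
\begin{equation}\label{e:bath}
\int_{\partial E}\|x\|\la x,\nu\ra=4\int_E\|x\|\ge3V\|y\| .
\end{equation}
The equality is the divergence theorem, and the inequality is trivial if $\|y\|=0$. Otherwise $y$ lies on the boundary of $\{\|x\|\le\|y\|\}$. By Lemma \ref{l:six}, this set has volume at most $6|\beta W|<V$. So the set $\{\|x\|\le t\}$ of volume $V$ has $t\ge\|y\|$. Among sets of volume $V$ it minimises the integral of $\|x\|$, and the minimum is $3Vt/4$. This proves \eqref{e:bath}.

Combining \eqref{e:wulff}, \eqref{e:mink}, \eqref{e:cone} and \eqref{e:bath}, and using $\la x,\nu\ra>0$, we get
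\[
6V\le2P_\Phi(E)\le\int_{\partial E}F\la x,\nu\ra\le3VF(y).
\]
This is the first bound in \eqref{e:two}.

Now let $x\in\partial E$. Lemma \ref{l:six} gives $|\co(\G x)|\ge V/6>6|\beta^2W|$. The same lemma, applied to $X=\co(\G x)$, then gives $\beta^2W\subset\co(\G x)$. On this set $F\ge F(x)\ge f(x)$. Together with the first bound, this proves the second.

\medskip
\noindent\emph{Step 2: We show that}
\begin{equation}\label{e:Lu}
Lu\ge\frac1{100}-2rK^* .
\end{equation}
Since $r<\beta$ and $\delta$ is small, by Lemma \ref{l:key} it is enough to prove that $rF\ge1.01$ on $rW$.

If $r\le\beta^2$, then $rF\ge r\mu=(\beta\mu+1)/2\ge1.05$ on $rW$. Otherwise put $\xi=1/\mu$ and write $r=\theta\beta^2+(1-\theta)\beta$, where
\[
1>\theta=\frac{\beta-r}{\beta(1-\beta)}\ge4(\beta-r)=2(\beta-\xi).
\]
By \eqref{e:two} and concavity, $F\ge2+\theta(\mu-2)$ on $rW$. Hence, on $rW$,
\begin{align*}
rF&\ge(\beta+\xi)\Big(1+(\beta-\xi)\Big(\frac1\xi-2\Big)\Big)
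=\beta-2\beta^2+\frac{\beta^2}{\xi}+2\xi^2\\
&\ge\beta-2\beta^2+3\Big(\frac{\beta^4}2\Big)^{1/3},
\end{align*}
by the arithmetic-geometric mean inequality. Now $\beta-2\beta^2=-0.055$ and $\beta^4/2>0.0457>0.357^3$. So $rF>1.016$.

\medskip
\noindent\emph{Step 3: $u\le0$ on $\partial E\cap\{x_3=0\}$.}
By symmetry it suffices to consider the arc $\gamma=\partial E\cap\mathcal C\cap\{x_3=0\}$. We parametrise it by arc length, from the $x_1$-axis to the diagonal $\{x_1=x_2\}$. Along $\gamma$ we have $\nu_3=N_3=0$ and $\nu_1\ge\nu_2\ge0$, and the unit tangent is $\tau=(-\nu_2,\nu_1,0)$.

By the symmetry $x_3\mapsto-x_3$, the vectors $\tau$ and $e_3$ are eigenvectors of both $A$ and $T$. Since $\nu_3\ge0$ for $x_3>0$, we have $\la Ae_3,e_3\ra\ge0$. Therefore $TA\tau=\kappa\tau$ with $\kappa\le H\le\mu$. The curve $z=x-N/\mu$ thus satisfies
\[
\dot z=(1-\kappa/\mu)\,\tau,\qquad1-\kappa/\mu\ge0 .
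\]
It follows that $z_1$ is non-increasing and $z_1+z_2$ is non-decreasing. By symmetry, $z$ starts at a point $(a,0,0)$ and ends at a point $(b,b,0)$. So along $\gamma$
\[
b\le z_1\le a,\qquad a\le z_1+z_2\le2b,
\]
and in particular $b\le a\le2b$. For any two points $z,z'$ of this curve we deduce that $z_1\ge z_1'/2$ and $z_1+z_2\ge(z_1'+z_2')/2$. Equivalently,
\begin{equation}\label{e:half}
\la z,v\ra\ge\tfrac12\la z',v\ra\qquad\text{for all }v\in\mathcal C\cap\{v_3=0\}.
\end{equation}

Fix $x\in\gamma$ and let $v=\nu(x)$. Let $x'$ maximise $\la\cdot,v\ra$ on $\overline E\cap\{x_3=0\}$. By symmetry we can take $x'\in\gamma$, and then $\nu(x')=v$. By \eqref{e:inner} the point $\beta N(x)$ is a competitor, so $\la x',v\ra\ge\beta\Phi(v)$. Now \eqref{e:half} gives
\[
\la x,v\ra-\frac{\Phi(v)}\mu\ge\frac12\Big(\beta-\frac1\mu\Big)\Phi(v).
\]
This says exactly that $u(x)\le0$.

\medskip
\noindent\emph{Step 4: $u\le0$ on $\partial E$.}
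Let $t>0$ be a regular value of $u$. By Step 3, $\Omega_t=\{u>t\}\cap\{x_3>0\}$ is a smooth subdomain of $\partial E$ with $u=t$ on its boundary. On $\Omega_t$ we have $\nu_3\ge0$. We also have $L\nu_3=\partial_3f\le0$, because $g$ is monotone. With $\eta=-\nabla u/|\nabla u|$, Green's formula gives
\begin{align*}
\int_{\Omega_t}\nu_3Lu
&=\int_{\Omega_t}uL\nu_3+\int_{\partial\Omega_t}\nu_3\la T\nabla u,\eta\ra-t\int_{\Omega_t}\Div_{\partial E}(T\nabla\nu_3)\\
&\le t\int_{\partial E}|\Div_{\partial E}(T\nabla\nu_3)| .
\end{align*}
Let $t\to0$. Since $u$ and $Lu$ are $\G$-invariant, we obtain
\[
\int_{\{u>0\}}\omega(\nu)\,Lu\le0,\qquad\text{where }\omega(v)=|v_1|+|v_2|+|v_3|\ge1 .
\]
On the other hand $\{u>0\}=\{\la x,\nu\ra<r\Phi(\nu)\}$, and $r\Phi\le h_E$ by \eqref{e:inner}. By \eqref{e:Lu} and the first inequality in \eqref{e:morse}, the same integral is at least $\HH^2(\{u>0\})/100$. Hence the open set $\{u>0\}$ is empty.

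\medskip
\noindent\emph{Step 5: Conclusion.}
We test $LS\ge-C\delta$ against the smooth function $-u\ge0$. Using \eqref{e:Lu} and the second inequality in \eqref{e:morse}, we find
\[
\frac1{100}\int_{\partial E}S\le\int_{\partial E}S\,Lu\le C\delta\int_{\partial E}(-u)\le C\delta\int_{\partial E}\la x,\nu\ra\le C\delta .\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm:cubic} and \ref{thm:crit}}
Multiplying $\Phi$ and $g$ by the same positive constant changes neither minimisers nor critical points. We may therefore assume that $|W|=|E|$.

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Let $E$ be a minimiser, and let $\Phi_j,\bar g_j,p_j,E_j$ be given by Lemma \ref{l:approx}. For large $j$ they satisfy \eqref{H}, with $\Lambda$ independent of $j$ and $\delta=1/j$. The sets $E_j$ are smooth by Theorem \ref{thm:DG}, and $\overline{E_j}$ is monotone by Lemma \ref{l:steiner}. Proposition \ref{p:cubic} and \eqref{e:hull} give $|\co(E_j)\setminus E_j|\le C/j$. Thus $E$ is the $L^1$ limit of the convex sets $\co(E_j)$, and so it is convex.
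\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
We first show that $\overline E$ is monotone, by Alexandrov's method of moving planes \cite{Ale}. Fix a root $e$ and let $x^t$ be the reflection of $x$ across $\{\la x,e\ra=t\}$. This reflection preserves $H$, because $\Phi$ is invariant. Since $g$ is strictly convex and invariant,
\[
f(x)<f(x^t)\qquad\text{whenever }\la x,e\ra>t>0.
\]
So for $t>0$ the reflection of $\partial E\cap\{\la x,e\ra>t\}$ satisfies $H<f$. It can touch $\partial E$ from inside neither away from the plane, by comparison of curvatures, nor tangentially on the plane, by Hopf's lemma. The plane can therefore be moved from $t=+\infty$ down to $t=0$ with the reflected cap staying in $\overline E$. As this holds for every root, $\overline E$ is monotone.

Proposition \ref{p:cubic} with $\delta=0$ now gives $S\equiv0$, and $E$ is convex by \eqref{e:hull}.
\end{proof}

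\section{Proof of Theorem \ref{thm:small}}\label{s:small}

We return to arbitrary $d\ge2$ and drop all symmetry assumptions.

\begin{prop}\label{p:small}
There is $\eps=\eps(d,\Lambda)>0$ with the following property. Assume \eqref{H}, let $E$ minimise \eqref{PV}, and suppose that $|Dg|\le\eps$ in $B_\Lambda$. Then $\int_MS\le C\delta$.
\end{prop}

\begin{proof}
We may assume that $\int_MS>0$. Put $P=P_\Phi(W)=d|W|$ and $w=\la x,\nu\ra$, so that $\int_Mw=P$. To shorten formulas we write $\Phi$ for $\Phi(\nu)$, and similarly for other functions of the normal.

\medskip
\noindent\emph{Step 1: The set $U=\{x\in M:S(x)>0\}$ is small.}
By \eqref{e:wulff} and $\mathcal F(E)\le\mathcal F(W)$,
\begin{equation}\label{e:per}
P\le P_\Phi(E)\le P+C\eps .
\end{equation}
In particular $\HH^n(M)\le C$. The oscillation of $f$ on $B_\Lambda$ is at most $C\eps$, so \eqref{e:mink} gives $|f-n|\le C\eps$ on $B_\Lambda$. Consequently
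\begin{equation}\label{e:near}
|Lw-n|\le C\eps,\qquad\sum_i\kappa_i^2\ge\frac{f^2}n\ge n-C\eps .
\end{equation}

By Theorem \ref{thm:DG}(i), $\nu$ maps $M\setminus U$ onto $\Sp^n$. On $M\setminus U$ we have $A\ge0$, hence $0\le K\le(f/n)^n\le1+C\eps$. The area formula gives
\[
P=\int_{\Sp^n}\Phi\det D^2\Phi\le\int_{M\setminus U}\Phi K\le(1+C\eps)\int_{M\setminus U}\Phi .
\]
Comparing with \eqref{e:per}, we conclude that $\HH^n(U)\le C\eps$.

\medskip
\noindent\emph{Step 2: A corrector.}
Let
\[
G=\Big\{x\in U:\ \sum_i\kappa_i^2\le n+\frac18\Big\}.
\]
On $G$ we have $\sum_i(\kappa_i-1)^2\le\frac18+C\eps\le\frac14$, so all $\kappa_i$ lie in $[\frac12,\frac32]$. Choose a compact set $G'\subset G$ with
\begin{equation}\label{e:Gprime}
\int_{G\setminus G'}S\le\eps\int_MS.
\end{equation}
By the area formula and Step 1,
\[
\int_{\nu(G')}\det D^2\Phi\le\int_{G'}K\le C\eps.
\]
As $\nu(G')$ is compact, there is a smooth even function $m$ on $\Sp^n$ such that
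\[
m\ge\eps\ \text{ on }\Sp^n,\qquad m\ge\det D^2\Phi\ \text{ on }\nu(G'),\qquad\int_{\Sp^n}m\le C\eps .
\]
The Minkowski problem with a smooth, positive, even datum has a smooth, origin-symmetric solution \cite{CY}. That is, there is a convex body $Z=-Z$ whose support function $k\ge0$ is smooth away from the origin and satisfies $\det D^2k=m$ on $\Sp^n$.

For $y\in Z$ we have $k\ge|\la y,\cdot\ra|$. The surface area of $Z$ is $\int m$, so the isoperimetric inequality gives
\[
c\,\eps|y|\le\int_{\Sp^n}km=d|Z|\le C\eps^{d/n}.
\]
Hence
\begin{equation}\label{e:ksmall}
0\le k\le|Dk|\le C\eps^{1/n}\qquad\text{on }\Sp^n .
\end{equation}
The matrices $ATA$ and $D^2k$ are non-negative, so $\tr(ATA\,D^2k)\ge0$ on $M$. On $G'$, the arithmetic-geometric mean inequality gives more:
\begin{equation}\label{e:gain}
\tr(ATA\,D^2k)\ge n\big((\det A)^2\det T\cdot m(\nu)\big)^{1/n}\ge nK^{2/n}\ge\frac n4 .
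\end{equation}

\medskip
\noindent\emph{Step 3: The test function.}
Define $r\in(0,1)$ by $r(n+\frac18)=n+\frac1{16}$, and set
\[
\psi_0=w-r\Phi,\qquad\psi=\psi_0-k .
\]
By \eqref{e:jack} and \eqref{e:near},
\[
L\psi\le n-r\sum_i\kappa_i^2-\tr(ATA\,D^2k)+C\eps .
\]
The right-hand side is at most $C$ on all of $M$. It is at most $-\frac1{16}+C\eps$ on $U\setminus G$, by the definition of $G$. The same bound holds on $G'$, by \eqref{e:near} and \eqref{e:gain}. Since $S=0$ outside $U$, \eqref{e:Gprime} gives, for small $\eps$,
\begin{equation}\label{e:cross}
\int_MS\,L\psi\le-\frac1{32}\int_MS .
\end{equation}

Next, \eqref{e:ibp}, \eqref{e:per} and \eqref{e:near} give
\[
Q(w)\le-nP+C\eps,\qquad Q(\Phi,w)\ge-nP-C\eps,\qquad Q(\Phi)\le-nP+C\eps .
\]
Thus $Q(\psi_0)\le-nP(1-r)^2+C\eps$. We have $k\ge0$, $L\psi_0\le C$ and $Lk\ge-C\eps$. Therefore, by \eqref{e:ksmall},
\begin{equation}\label{e:neg}
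Q(\psi)=Q(\psi_0)+2\int_Mk\,L\psi_0-\int_Mk\,Lk\le-nP(1-r)^2+C\eps^{1/n}\le0
\end{equation}
for small $\eps$. Similarly $\big|\int_M\psi-(1-r)P\big|\le C\eps^{1/n}$, so $c\le\int_M\psi\le C$.

\medskip
\noindent\emph{Step 4: Conclusion.}
Let $a=\int_MS\big/\int_M\psi>0$. The function $S-a\psi$ has zero mean. By stability, \eqref{e:ibp}, \eqref{e:cross} and \eqref{e:neg},
\[
0\le Q(S-a\psi)=Q(S)+2a\int_MS\,L\psi+a^2Q(\psi)\le\Big(C\delta-\frac a{16}\Big)\int_MS .
\]
Hence $a\le C\delta$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $E$ minimise \eqref{PV} and put $s=(V/|W|)^{1/d}$. By \cite[Theorem 1]{FM}, which holds for every surface tension, $E\subset x_0+2sW$ for some $x_0$ once $V$ is small. Comparing $E$ with $sW$ and using \eqref{e:wulff}, we get $\int_Eg\le\int_{sW}g$. By coercivity, $x_0$ stays in a bounded set as $V\to0$.

The set $\tilde E=(E-x_0)/s\subset2W$ is a minimiser of volume $|W|$ for the convex potential $\tilde g(x)=s\,g(x_0+sx)$. Fix $\Lambda$ with $B_{2/\Lambda}\subset W\subset B_{\Lambda/4}$. The Lipschitz constant of $\tilde g$ on $B_{2\Lambda}$ is $O(s^2)$, uniformly in the choice of $E$. For $V\le V_0$ it is thus at most $\eps(d,\Lambda)/2$.

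Apply Lemma \ref{l:approx} to $\tilde E$, with $\rho=\Lambda/2$. For large $j$, the resulting sets $E_j$ satisfy the hypotheses of Proposition \ref{p:small} with $\delta=1/j$. By \eqref{e:hull}, $|\co(E_j)\setminus E_j|\le C/j$. So $\tilde E$ is an $L^1$ limit of convex sets, and $E$ is convex.
\end{proof}

\appendix
\section{An approximation lemma}\label{s:app}

Smoothing the data alone would produce some minimiser in the limit, but not necessarily a given one. We select a given minimiser by adding a small non-convex term to the potential. This is the reason for the function $p$ in \eqref{H}. Recall that minimisers are bounded \cite[Section 4.2]{FM}.

\begin{lemma}\label{l:approx}
Let $\Phi$ be a surface tension, let $g$ be convex and coercive, and let $E\subset B_\rho$ minimise \eqref{PV}. Then there are
\begin{itemize}
\item[-] regular surface tensions $\Phi_j\to\Phi$, whose Wulff shapes have volume $|W|$,
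\item[-] mollifications $\bar g_j$ of $g$ at scales tending to zero,
\item[-] smooth functions $p_j$ with $|p_j|,|Dp_j|,|D^2p_j|\le1/j$,
\end{itemize}
such that any minimisers $E_j$ of volume $V$ for the data $(\Phi_j,\bar g_j+p_j)$ converge to $E$ in $L^1$ and lie in $B_{2\rho}$ for large $j$.

Under the hypotheses of Theorem \ref{thm:cubic}, one can moreover take $\Phi_j$ and $\bar g_j$ invariant, $\bar g_j$ strictly convex, and $p_j$ monotone.
\end{lemma}

\begin{proof}
Here constants may depend on $\Phi$, $g$ and $E$, but not on $j$. Let $\eta_\tau$ be a standard radially non-increasing mollifier. Put $q_j=1_E*\eta_{1/j}$ and $p_j=-t_jq_j$, with $t_j\in(0,1)$ so small that the bounds on $p_j$ hold. Let $\eps_j=t_j/j$.

Choose $\bar g_j=g*\eta_{\tau_j}$ with $\tau_j\le1/j$ and $\int_E(\bar g_j-g)\le\eps_j$. By Jensen's inequality, $\bar g_j\ge g$. Choose a regular $\Phi_j$ with $|\Phi_j-\Phi|\le\eps_j\Phi$ and with Wulff shape of volume $|W|$, see \cite[Section 3.4]{Sch}. In the cubic case we average $\Phi_j$ over $\G$ before normalising the volume; the function $p_j$ is then monotone by Lemma \ref{l:steiner}.

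Comparing $E_j$ with $E$, we see that $P_\Phi(E_j)\le C$ and that
\[
\mathcal F(E_j)-t_j\int_{E_j}q_j\le\mathcal F(E)-t_j\int_Eq_j+C\eps_j .
\]
Since $\mathcal F(E_j)\ge\mathcal F(E)$, it follows that $\int_{E_j}q_j\ge\int_Eq_j-C/j$. As $q_j\to1_E$ in $L^1$, we get $|E_j\cap E|\to V$. Hence $E_j\to E$ in $L^1$.

It remains to confine $E_j$. Fix $X\in C_c^\infty(\R^d;\R^d)$ with $\int_E\Div X>0$. For large $j$, any $x$, and $s\le s_0$ with $s_0$ small, the set $E_j\setminus B_s(x)$ is close to $E$ in $L^1$. Flowing it along $X$ for a time at most $C|E_j\cap B_s(x)|$ restores its volume, and changes its energy by at most $C|E_j\cap B_s(x)|$. The potentials are uniformly bounded from below, so minimality gives
\[
P_{\Phi_j}(E_j)\le P_{\Phi_j}(E_j\setminus B_s(x))+C|E_j\cap B_s(x)| .
\]
By the usual argument \cite[Theorem 21.11]{Mag}, after decreasing $s_0$ this implies $|E_j\cap B_s(x)|\ge cs^d$ for all $s\le s_0$ and all $x$ in the support of $1_{E_j}$. Since $|E_j\setminus B_\rho|\to0$, we conclude that $E_j\subset B_{2\rho}$ for large $j$.
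\end{proof}

\end{document}
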